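\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[margin=.75in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{remark}[lem]{Remark}
\newtheorem{definition}[lem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ca}{\mathsf{Ca}}
\newcommand{\Rey}{\mathsf{R}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\nv}{\mathsf{v}}
\newcommand{\nh}{\mathsf{e}}
\newcommand{\np}{\mathsf{p}}
\newcommand{\nd}{\mathsf{d}}
\newcommand{\nn}{\mathsf{n}}

\title[Navier-Stokes bores]{Existence, stability, and fingering of bore waves for the free boundary Navier-Stokes system}
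\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a layer of viscous incompressible fluid with surface tension that flows down an inclined plane without slipping. For every ratio of the two asymptotic depths and every inclination, we construct smooth traveling bores at small Reynolds and capillary numbers. On gentle slopes we prove that these bores are nonlinearly asymptotically stable under three-dimensional, exponentially localized perturbations. On steep slopes we prove that they are nonlinearly unstable to transverse perturbations, which is the onset of fingering.
\end{abstract}

\maketitle

\section{Introduction}

A layer of viscous incompressible fluid running down a plane of inclination $\theta\in(0,\pi/2]$ is governed by the free boundary Navier-Stokes system. Let $x=(x_1,x_2)$ be coordinates along the plane, with $x_1$ pointing downhill, and let $y$ be the distance from it. In coordinates that move downhill with speed $c$, the nondimensional system is
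\begin{equation}\label{ns}
\begin{cases}
\Rey\bigl(\partial_tu+(u-ce_1)\cdot\nabla u\bigr)-\Delta u+\nabla p=e_1,\quad \dv u=0&\text{in }\{0<y<h\},\\
(pI-\mathbb Du)N=\bigl(h\cot\theta-\Ca^{-1}\kappa(h)\bigr)N,\quad \partial_th-c\partial_1h=u\cdot N&\text{on }\{y=h\},\\
u=0&\text{on }\{y=0\}.
\end{cases}
\end{equation}
Here $h(x,t)>0$ is the depth, $u$ is the velocity relative to the plane, and $p-y\cot\theta$ is the pressure. We write $\mathbb Du=\nabla u+\nabla u^{\mathsf T}$, $N=(-\nabla h,1)$, and $\kappa(h)=\dv(\nabla h/|N|)$. For a fluid of density $\rho_0$, viscosity $\mu_0$, and surface tension $\sigma_0$ under gravity $g_0$, the unit of length is the upstream depth $h_0$ and the unit of speed is $u_0=\rho_0g_0h_0^2\sin\theta/\mu_0$. The Reynolds and capillary numbers are $\Rey=\rho_0u_0h_0/\mu_0$ and $\Ca=\mu_0u_0/\sigma_0$.

For each constant depth $h$ the system is solved by the Nusselt flow $u=(hy-y^2/2)e_1$, whose flux is $h^3/3$. By a bore of depth ratio $b\in(0,1)$ we mean a steady two-dimensional solution of \eqref{ns} that tends to the Nusselt flow of depth $1$ as $x_1\to-\infty$ and to that of depth $b$ as $x_1\to+\infty$. Conservation of mass forces
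\begin{equation}\label{flux}
\int_0^hu_1\,dy=ch-A,\quad\text{where }c=\frac{1+b+b^2}{3}\text{ and }A=\frac{b(1+b)}{3}.
\end{equation}

The first Navier-Stokes bores were constructed by Stevenson and Tice \cite{ST}. Their solutions are perturbations of viscous Saint-Venant profiles, and for this reason they require a Navier condition with slip length much larger than the depth. Capillarity does not enter their leading order profiles. Meng and Tice \cite{MT} then constructed bores with capillarity, but for the Saint-Venant system only. These works leave open whether Navier-Stokes bores exist under the no-slip condition, whether capillarity can shape them at leading order, and whether any of them is stable. We answer these three questions.

Define $\ep>0$, $\sigma\in(0,1]$, and $g\in[0,1)$ by
\begin{equation}\label{scales}
g=\ep\cot\theta,\quad\sigma=\ep^3/\Ca,\quad\text{and}\quad g+\sigma=1,
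\end{equation}
and note that $\ep\le\Ca^{1/3}$. On space and time scales of size $1/\ep$, the formal limit of \eqref{ns} is the lubrication equation
\begin{equation}\label{lub}
\partial_th+\partial_1\bigl(h^3/3-ch\bigr)=\dv\bigl((h^3/3)\nabla(gh-\sigma\Delta h)\bigr).
\end{equation}
Its fronts are the positive solutions of
\begin{equation}\label{ode}
\sigma H'''-gH'=F(H),\quad H(-\infty)=1,\quad H(+\infty)=b,
\end{equation}
where
\begin{equation}
F(r)=\frac{3(cr-A)}{r^3}-1=\frac{(1-r)(r-b)(r+1+b)}{r^3}.
\end{equation}
In Section \ref{sec_front} we construct a continuous family $H_\sigma$, $0\le\sigma\le1$, of nondegenerate fronts. Our first theorem lifts the family to \eqref{ns}.

\begin{thm}[Proved in Section \ref{sec_exist}]\label{main_exist}
Fix $b\in(0,1)$. There exist $\delta_0,C>0$ with the following property. If $\theta\in(0,\pi/2]$, $\Ca>0$, $\Rey\ge0$, and $\delta:=\Ca^{1/3}+\Rey\le\delta_0$, then \eqref{ns} has a smooth bore $(\bar u,\bar p,\bar h)$ of depth ratio $b$. It converges exponentially to its limits, together with all derivatives, and
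\begin{equation}
\sup_{x_1\in\R}|\bar h(x_1)-H_\sigma(\ep x_1)|\le C\delta.
\end{equation}
\end{thm}

Next we consider three-dimensional perturbations of this bore that are $L$-periodic in $x_2$. A perturbation consists of a velocity $v$ and a surface displacement $\eta$. We measure it in a Hilbert space $\cX$, defined in Section \ref{sec_evol}, whose norm carries the weight $\cosh(\alpha\ep x_1)$ for a constant $\alpha=\alpha(b)>0$. The norm controls $\eta$ in $H^4$, and it controls $v$ and two of its tangential derivatives in $H^1$.

\begin{definition}
The bore is \emph{asymptotically stable} with period $L$ if there exist $\rho,\nu,C>0$ such that every $(v_0,\eta_0)\in\cX$ of norm at most $\rho$ generates a global strong solution of \eqref{ns} with
\begin{equation}
\|(v,\eta)(t)-(v^s,\eta^s)\|_{\cX}\le Ce^{-\nu t}\|(v_0,\eta_0)\|_{\cX}\text{ for }t\ge0.
\end{equation}
Here $(v^s,\eta^s)$ represents the bore translated by the distance $s$ determined by $(1-b)Ls=\int\eta_0\,dx$. The bore is \emph{unstable} with period $L$ if there exist $\rho>0$ and arbitrarily small data in $\cX$, with $\int\eta_0\,dx=0$, whose solutions reach the norm $\rho$.
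\end{definition}

Since mass is conserved and translation changes the mass, such an instability cannot be a mere drift of the bore. Our second and third theorems show that the outcome is governed by the ratio $\tan^3\theta/\Ca=\sigma/g^3$.

\begin{thm}[Proved in Section \ref{sec_stab}]\label{main_stable}
Fix $b\in(0,1)$ and $\ell_0\ge1$. There exists $\delta_1>0$ such that if
\begin{equation}
\Ca\le\delta_1,\quad0<\Rey\le\delta_1\Ca^{1/3},\quad\text{and}\quad\tan^3\theta\le\delta_1\Ca,
\end{equation}
then the bore of Theorem \ref{main_exist} is asymptotically stable with every period $L\le\ell_0\cot\theta$.
\end{thm}

\begin{thm}[Proved in Section \ref{sec_stab}]\label{main_unstable}
Fix $b\in(0,1)$. There exist $\delta_2,\ell_1>0$ such that if
\begin{equation}
\Ca\le\delta_2,\quad0<\Rey\le\delta_2\Ca^{1/3},\quad\text{and}\quad\Ca\cot^3\theta\le\delta_2,
\end{equation}
then the bore of Theorem \ref{main_exist} is unstable with every period $L\ge\ell_1\Ca^{-1/3}$. The linearized system has exponentially growing solutions proportional to $e^{ikx_2}$ with $k\ne0$.
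\end{thm}

\begin{remark}
Fix a fluid and any two depths, and let $\theta\to0$. Then $\Rey$ and $\Ca$ are proportional to $\sin\theta$, so Theorem \ref{main_stable} applies: on every sufficiently gentle slope the two depths are joined by a stable bore. Fix instead a fluid, $\theta$, and $b$, and let $h_0\to0$. Then $\Ca\sim h_0^2$ and $\Rey\sim h_0^3$, so Theorem \ref{main_unstable} applies. In this case the bore has a capillary ridge, $\sup\bar h>1$, because $H_1$ oscillates as $x_1\to-\infty$.
\end{remark}

\begin{remark}
The amplitude $1-b$ is unrestricted, but the thresholds $\delta_i$ depend on $b$ and are not explicit. The constants $\rho,\nu,C$ in the definition may depend on all of the parameters. For intermediate values of $\tan^3\theta/\Ca$ we do not decide stability. Theorem \ref{transfer} reduces that question to an eigenvalue problem for \eqref{lub}.
\end{remark}

The proofs have two main ingredients. The first is that $H_\sigma$, although it may oscillate, crosses the maximum point of $F$ exactly once. This gives its nondegeneracy and the sign of the long wave growth rate. The second is a resolvent estimate for the linearization of \eqref{ns} that is uniform in the closed right half plane and in the singular limit. It bounds the solution by a negative Sobolev norm of $\eta$, and in that norm the comparison with \eqref{lub} needs only one test function.

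We end with a discussion of earlier work. The fingering of viscous fronts was observed by Huppert \cite{Huppert}. It was studied numerically and asymptotically for \eqref{lub} by Troian, Herbolzheimer, Safran, and Joanny \cite{THSJ} and by Bertozzi and Brenner \cite{BB}, who found linear stability below a critical angle. The long wave formula \eqref{longwave} is taken from this literature; see also Bertozzi, M\"unch, Shearer, and Zumbrun \cite{BMSZ}. Existence of heteroclinic orbits for equations such as \eqref{ode}, and the Lyapunov function we use, are classical \cite{KH,Troy}. For the inviscid Saint-Venant system, the stability of hydraulic shocks was proved by Yang and Zumbrun \cite{YZ} and Sukhtayev, Yang, and Zumbrun \cite{SYZ}. For inclined Navier-Stokes flow, Tice \cite{Tice} studied the stability of periodic flat layers, Ueno and Iguchi \cite{UI} justified thin film approximations near the flat state, and Abraham and Wheeler \cite{AW} constructed periodic roll waves. Banihashemi and Nguyen \cite{BN} proved the stability of periodic waves driven by an applied stress in Stokes flow, and their coercivity and commutator estimates are close to Step 2 of Proposition \ref{maxreg}. Our flattening follows Beale \cite{Beale}, and our use of exponential weights follows Sattinger \cite{Sattinger}. We know of no earlier stability or instability theorem for a Navier-Stokes bore.

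\section{The lubrication front}\label{sec_front}

This section treats \eqref{ode} for $\sigma\in[0,1]$ and $g=1-\sigma$. Throughout the paper $b$ is fixed, and the constants in $\lesssim$ and $O(\cdot)$ depend only on $b$ unless we say otherwise. We write $H^r_\alpha=\{\eta:\cosh(\alpha x_1)\eta\in H^r\}$, $\br{\xi}=(1+|\xi|^2)^{1/2}$, and
\begin{equation}
P=\sigma\partial^3-g\partial,\qquad K=(1-P)^{-1}.
\end{equation}
The symbol of $1-P$ is $1+i(g\xi+\sigma\xi^3)$, whose modulus is comparable to $\br{\xi}+\sigma|\xi|^3$. Hence $K:H^k\to H^{k+1}$ is uniformly bounded, and $K:H^k\to H^{k+3/4}$ is norm continuous in $\sigma\in[0,1]$.

Set $\Phi(r)=\int_b^rF$, $r_-=b(1+b)/2$, and $r_+=(1+b)/(2b)$. Then
\begin{equation}\label{Phi}
\Phi(r)=\frac{(r-b)^2(r_+-r)}{r^2}\quad\text{and}\quad\Phi(1)-\Phi(r)=\frac{(r-1)^2(r-r_-)}{r^2}.
\end{equation}
We have $F'>0$ on $(0,r_c)$ and $F'<0$ on $(r_c,\infty)$, where $r_c=3A/(2c)\in(b,1)$. Substitution gives
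\begin{equation}\label{rc}
r_c-b=\frac{b(1-b)}{2}\cdot\frac{1+2b}{1+b+b^2}\quad\text{and}\quad\frac{\Phi(r_c)}{\Phi(1)-\Phi(r_c)}=\Bigl(\frac{1+2b}{2+b}\Bigr)^3\le1.
\end{equation}

Both equilibria are hyperbolic, so a front converges exponentially with all of its derivatives. Along any solution,
\begin{equation}\label{lyap}
\mathcal E=\sigma H'H''-\Phi(H)\quad\text{satisfies}\quad\mathcal E'=\sigma(H'')^2+g(H')^2.
\end{equation}
Thus $0\le\Phi(H)\le\Phi(1)$ at the critical points of a front, and \eqref{Phi} shows that $r_-\le H\le r_+$ everywhere. We call a front \emph{simple} if $H(0)=r_c$, $H'(0)<0$, and $H\ne r_c$ away from $0$. The next lemma prevents a simple front from acquiring new crossings.

\begin{lem}\label{noturn}
If $\sigma>0$ and $H$ is a front, then there is no point at which $H=r_c$, $H'=0$, and $H''\ne0$.
\end{lem}
\begin{proof}
Such a point is an endpoint of a maximal interval on which $H'>0$. The interval is bounded, since $H(+\infty)<r_c<H(-\infty)$. Let $(r_1,r_2)$ be its image, and regard $Y=\sigma(H')^3/3$ as a function of $r=H$. Then $Y_r=\sigma H'H''$, so $Y$ and $Y_r$ vanish at $r_1$ and $r_2$. Moreover,
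\begin{equation}
Y_{rr}=F+G,\quad\text{where }G=\frac{\sigma(H'')^2}{H'}+gH'\ge\frac{Y_r^2}{3Y}=\frac43\bigl((\sqrt Y)_r\bigr)^2.
\end{equation}
The function $G$ is integrable by \eqref{lyap} and is not identically zero. Integration by parts gives
\begin{equation}\label{moment}
\int_{r_1}^{r_2}\varphi\,(F+G)\,dr=0\text{ for every affine function }\varphi.
\end{equation}

Suppose that $r_1=r_c$. Taking $\varphi=r_2-r$ shows that the mean of $\Phi$ over $[r_c,r_2]$ is less than $\Phi(r_c)$. However, $\Phi\ge\Phi(r_c)$ on $[r_c,1]$. If $r_2>1$, then $\Phi$ is concave on $[1,r_2]$ and $\Phi(r_2)\ge0$, so its mean there is at least $\Phi(1)/2$, which is at least $\Phi(r_c)$ by \eqref{rc}. This is a contradiction.

Suppose that $r_2=r_c$, and set $d=b-r_-=b(1-b)/2$. Taking $\varphi=1$ shows that $0<b-r_1\le d$, while \eqref{rc} gives $d\le r_c-b\le4d/3$. We have
\begin{equation}
Y(b)=\int_b^{r_c}(r-b)Y_{rr}\,dr\ge\int_b^{b+d}(r-b)F\,dr\quad\text{and}\quad\int_b^{r_c}G\,dr\ge\frac{4Y(b)}{3(r_c-b)}\ge\frac{Y(b)}{d}.
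\end{equation}
Take $\varphi=1+(r-b)/(b-r_1)$ in \eqref{moment}. Since $F$ has the sign of $r-b$ on $(0,1)$, we have $\max(\varphi,0)F\ge(1+(r-b)/d)F$ on $[b-d,r_c]$. Writing $r=b+d\tau$, we deduce that
\begin{equation}\label{contr}
0\ge\int_{-1}^1(1+\tau)F(b+d\tau)\,d\tau+\int_0^1\tau F(b+d\tau)\,d\tau.
\end{equation}
With $t=1+\tau/2$, $s=b\tau/2$, and $k=d(1-b)(1+2b)/b^3$, we have
\begin{equation}
F(b+d\tau)=\frac{k\tau}{t^3}\cdot\frac{1-s}{(1-s/t)^3}\cdot\Bigl(1+\frac{d\tau}{1+2b}\Bigr).
\end{equation}
For $-1\le\tau\le0$ the last two factors lie in $(0,1]$. For $0\le\tau\le1$ they are at least $1$, because $(1-s/t)^3\le(1-2s/3)^2\le1-s$. In both cases $F(b+d\tau)\ge k\tau/t^3$. The right side of \eqref{contr} is therefore at least
\begin{equation}
8k\Bigl(\int_{1/2}^{3/2}\frac{(t-1/2)(t-1)}{t^3}\,dt+\int_1^{3/2}\frac{(t-1)^2}{t^3}\,dt\Bigr)=8k\Bigl(\log\frac92-\frac32\Bigr).
\end{equation}
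This is positive since $e^3<20.1<81/4$, and we again have a contradiction.
\end{proof}

The value of a single crossing comes from the following fact.

\begin{lem}\label{coop}
Let $\beta$ be continuous with $x\beta(x)\ge0$. If $P\eta=\beta\eta$, $\eta(0)=0$, and $\eta(\pm\infty)=0$, then $\eta=0$.
\end{lem}
\begin{proof}
For $\sigma=0$ the equation has order one. For $\sigma>0$ and $x\ge0$, the first order system for $(\eta,\eta',\eta'')$ has nonnegative coefficients. If $\eta'(0)\eta''(0)\ge0$, then after a change of sign $\eta$ is nonnegative and nondecreasing on $[0,\infty)$, and so it vanishes. Otherwise the same argument applies to $\eta(-x)$, which solves the equation with coefficient $-\beta(-x)$.
\end{proof}

\begin{prop}\label{front}
For each $\sigma\in[0,1]$ there is exactly one simple front $H_\sigma$, and the following hold.
\begin{enumerate}
\item The map $\sigma\mapsto H_\sigma-H_0$ is continuous into $H^k$ for every $k$.
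\item The solutions of $P\eta=F'(H_\sigma)\eta$ that vanish at $\pm\infty$ are the multiples of $H_\sigma'$.
\item There exists $\alpha_0\in(0,1/2]$ such that $H_\sigma'$ is bounded in each $H^k_{\alpha_0}$, uniformly in $\sigma$, and
\begin{equation}\label{odeiso}
\zeta\mapsto\Bigl((P-F'(H_\sigma))K\zeta,\int_\R H_\sigma'K\zeta\,dx\Bigr)
\end{equation}
is an isomorphism from $H^{10}_{\alpha_0}$ to $H^{10}_{\alpha_0}\times\R$ with uniformly bounded inverse.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: Uniqueness and nondegeneracy.} If $H$ is simple, then $xF'(H(x))\ge0$. Since $H'(0)\neq0$, Lemma \ref{coop} gives the second item. The same lemma, applied to the difference of two simple fronts, gives uniqueness. The Fredholm index of $P-F'(H)$ is the number of characteristic roots with positive real part at $-\infty$ minus their number at $+\infty$ \cite{Palmer}. Since $F'(1)<0<F'(b)$, this is $2-1$ if $\sigma>0$ and $1-0$ if $\sigma=0$. Thus $(P-F'(H))K$ maps $H^k$ onto itself with a one-dimensional kernel.

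\emph{Step 2: Continuation.} At $\sigma=0$ the equation $H'=-F(H)$ provides a simple front $H_0$. For $k\ge1$ consider
\begin{equation}
(\sigma,\zeta)\mapsto\bigl(P(H_0+K\zeta)-F(H_0+K\zeta),\,(K\zeta)(0)\bigr)\in H^k\times\R,\quad\zeta\in H^k.
\end{equation}
As $PK=K-1$, this map and its $\zeta$-derivative are continuous up to $\sigma=0$. By Step 1 the derivative is invertible at any simple front. Simplicity survives $C^1_b$-small perturbations that fix $H(0)$. The implicit function theorem therefore shows that the set of $\sigma$ admitting a simple front is open in $[0,1]$, and that the first item holds on it.

Let $\sigma_n\to\sigma>0$ with $\sigma_n$ in this set. The bounds $r_-\le H_{\sigma_n}\le r_+$ and the equation bound all derivatives. A subsequence then converges locally to a solution $H$ with $H\ge r_c$ on $(-\infty,0]$ and $H\le r_c$ on $[0,\infty)$. By \eqref{lyap} its limit sets consist of equilibria, so $H$ is a front. Suppose that $H=r_c$ and $H'=0$ at some point. Lemma \ref{noturn} gives $H''=0$ there, and $\sigma H'''=F(r_c)>0$. Then $H$ crosses $r_c$ upward, which is impossible. Hence $H$ is simple, and the set is all of $[0,1]$.

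\emph{Step 3: Weights.} By Step 1 and the compactness of $[0,1]$, the map \eqref{odeiso} is uniformly invertible without the weight. Conjugation by $\cosh(\alpha_0x)$ changes $P$ by an operator of size $O(\alpha_0)$ relative to $1-P$, so invertibility persists for small $\alpha_0$. By uniqueness in the unweighted space, the weighted solution with data $(0,\int(H_\sigma')^2)$ satisfies $K\zeta=H_\sigma'$. The higher bounds follow by iterating $H_\sigma'=K\bigl((1-F'(H_\sigma))H_\sigma'\bigr)$.
\end{proof}

The last lemma of the section is responsible for fingering.

\begin{lem}\label{sign}
If $\sigma>0$ and $H=H_\sigma$, then $\int_\R H(H')^3\,dx<0$.
\end{lem}
\begin{proof}
The front is analytic, so $\R$ splits into maximal intervals of strict monotonicity. By \eqref{lyap}, the values of $\Phi(H)$ at their successive endpoints, finite or not, strictly decrease. On each interval regard $Z=(H')^2/2$ as a function of $r=H$. Then $Z_r=H''$ is absolutely continuous and $\sigma Z_{rr}=g+F/H'$. The interval contributes $\pm\int2rZ\,dr$ to the integral, with the sign of $H'$. Denote $Z$ by $Z_+$ on an increasing interval and by $Z_-$ on an adjacent decreasing one. The difference $D=Z_--Z_+$ vanishes with its first derivative at the shared extremum, and $D_{rr}$ has the sign of $-F$.

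Take an increasing interval in $(0,\infty)$, with range $(r_1,r_2)$ and $r_2<r_c$. Let the preceding decreasing interval have range $(r_1,r_3)$. Then $\Phi(r_3)>\Phi(r_1)>\Phi(r_2)$. Since $\Phi$ decreases on $(0,b]$ and increases on $[b,1]$, we find that $r_1<b$ and $r_3>r_2$. For $r\le b$ the function $D$ is convex, and hence nonnegative. For $b\le r\le r_2$ it is concave, and $D(r_2)=Z_-(r_2)\ge0$. Thus $Z_-\ge Z_+$ on $(r_1,r_2)$.

Now take an increasing interval in $(-\infty,0)$, with range $(r_1,r_2)$ and $r_1>r_c$. Let the following decreasing interval have range $(r_3,r_2)$. From $\Phi(r_1)>\Phi(r_2)>\Phi(r_3)$ we get $r_2>1$ and $r_3<r_1$. This time $D$ is convex for $r\ge1$ and concave for $r\le1$, with $D(r_1)\ge0$. Again $Z_-\ge Z_+$.

Every positive contribution is thus canceled by part of a negative one. Only the decreasing interval through $0$ can be used twice, and it is used on disjoint ranges that omit a neighborhood of $r_c$. The total is negative.
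\end{proof}

\section{Construction of the bores}\label{sec_exist}

The goal of this section is Theorem \ref{main_exist}. From now on we use $\ep x$ and $\ep t$ as variables, keeping the names $x$ and $t$. The symbols $\nabla,\dv,\Delta$ act in $x$ only. Set
\[
\nabla_\ep=(\ep\nabla,\partial_y),\quad\mathbb T(u,p)=\mathbb D_\ep u-pI,\quad N=(-\ep\nabla h,1),\quad\kappa_\ep(h)=\dv(\nabla h/|N|).
\]
Then \eqref{ns} becomes
\begin{equation}\label{nss}
\begin{cases}
\Rey\bigl(\ep\partial_tu+(u-ce_1)\cdot\nabla_\ep u\bigr)-\dv_\ep\mathbb T(u,p)=e_1,\quad\dv_\ep u=0&\text{in }\{0<y<h\},\\
\mathbb T(u,p)N+\ep^{-1}\bigl(gh-\sigma\kappa_\ep(h)\bigr)N=0&\text{on }\{y=h\},\\
\partial_th-c\partial_1h+\dv\int_0^h(u_1,u_2)\,dy=0,\quad u|_{y=0}=0.
\end{cases}
\end{equation}
We write $H=H_\sigma$ and use the Fourier multipliers
\begin{equation}
\Lambda=(1-\ep^2\Delta)^{1/2}\quad\text{and}\quad E=\exp\bigl((1-z)^2\ep^2\Delta\bigr),\quad0\le z\le1.
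\end{equation}
By interpolation and duality, multiplication by a $C^k_b$ function is bounded on $\Lambda^rL^2$ for $|r|\le k$, uniformly in $\ep$. The norm of $H^r_\alpha$ is equivalent to $\sum_\pm\|e^{\pm\alpha x_1}\eta\|_{H^r}$, so multipliers are estimated there by shifting $\xi_1$ to $\xi_1\pm i\alpha$. For $\alpha\le\alpha_0$, with $\alpha_0$ small, this does not affect the symbol bounds used below.

In this section $x\in\R$. Let $\cH=H^{10}_{\alpha_0}$, which is an ideal in the algebra $\mathcal M=C^{10}_b+\cH$. Let $\mathcal Z$ be the space with norm $\|\eta\|_{\mathcal Z}=\|\Lambda^{-3/2}(1-P)\eta\|_{\cH}$. Since $\ep\le\delta\le1$ and $\ep^3=\Ca\,\sigma$, we have $\br{\ep\xi}^3\lesssim\br\xi+\sigma|\xi|^3$ and $\ep\br\xi\br{\ep\xi}^2\lesssim\delta(\br\xi+\sigma|\xi|^3)$. Hence
\begin{equation}\label{Zest}
\|\Lambda^{3/2}\eta\|_{\cH}\lesssim\|\eta\|_{\mathcal Z}\quad\text{and}\quad\ep\|\Lambda^{1/2}\eta\|_{H^{11}_{\alpha_0}}\lesssim\delta\|\eta\|_{\mathcal Z}.
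\end{equation}
On the strip $\R\times(0,1)$ we write $\nabla_\ep=(\ep\partial_x,\partial_z)$. The symbols of $E-1$ and $\nabla_\ep E$ are $O(\ep\br\xi)$, and the symbol of $\nabla_\ep^2E$ is $O(\ep\br\xi\br{\ep\xi}^{1/2})$ in $L^2_z$. Therefore
\begin{equation}\label{Eest}
\|E\eta-\eta\|_{L^\infty_z\cH}+\|\nabla_\ep E\eta\|_{L^\infty_z\cH}+\|\nabla_\ep^2E\eta\|_{L^2_z\cH}\lesssim\delta\|\eta\|_{\mathcal Z}.
\end{equation}

Let $W$ consist of the $\phi\in H^2(\R\times(0,1))$ with $\phi=\phi_z=0$ at $z=0$, normed by $\|\nabla^2_\ep\phi\|_{L^2}$. This norm also controls $\phi$ and $\nabla_\ep\phi$ in $L^\infty_zL^2_x$. Let $W_0$ be the kernel of the trace $\gamma\phi=\phi(\cdot,1)$. We define $\cW$, $\cW_0$, and $\cW'$ by requiring that $\partial_x^j(\cosh(\alpha_0x)\,\cdot\,)$, for $j\le10$, lie in $W$, $W_0$, and the dual $W'$, respectively. Put $\varpi(z)=(3z^2-z^3)/2$. The trace $\gamma:W\to\Lambda^{-3/2}L^2$ and its right inverse $\varpi E$ are uniformly bounded. So the elements of $\cW'$ that annihilate $W_0$ are exactly the functionals $\br{d,\gamma\,\cdot\,}$ with $\Lambda^{-3/2}d\in\cH$, with uniformly equivalent norms.

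\begin{proof}[Proof of Theorem \ref{main_exist}]
The proof has four steps.

\emph{Step 1: The weak formulation.} For a stream function $\psi$ write $u_\psi=(\psi_y,0,-\ep\psi_x)$. A steady solution $u=u_\psi$ with flux \eqref{flux} is characterized by $\psi=\psi_y=0$ at $y=0$, by $\psi=ch-A$ at $y=h$, and by
\begin{multline}\label{weak}
\iint_{0<y<h}(\psi_{yy}-\ep^2\psi_{xx})(\phi_{yy}-\ep^2\phi_{xx})+4\ep^2\psi_{xy}\phi_{xy}+\Rey\bigl((u-ce_1)\cdot\nabla_\ep u\bigr)\cdot u_\phi\\
=\int_\R\bigl(1-gh'+\sigma\kappa_\ep(h)'\bigr)\phi(x,h(x))\,dx
\end{multline}
for all compactly supported $\phi$ with $\phi=\phi_y=0$ at $y=0$. The pressure is recovered as a Lagrange multiplier. We set
\begin{equation}
h=H+\eta,\quad y=Y(x,z)=z(H+E\eta),\quad\text{and}\quad\psi=\bigl(c(H+E\eta)-A\bigr)\varpi(z)+\chi(x,z),
\end{equation}
with $(\chi,\eta)$ in a ball of $\cW_0\times\mathcal Z$ whose small radius depends only on $b$. The boundary conditions on $\psi$ then hold. Let $\mathcal F(\chi,\eta)$ be the left side of \eqref{weak} minus the right side, viewed as a functional of $\phi(x,z)\in W$. Define
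\begin{equation}
B_h(\chi,\phi)=\iint h\,(h^{-2}\chi_{zz}-\ep^2\chi_{xx})(h^{-2}\phi_{zz}-\ep^2\phi_{xx})+4h^{-1}\ep^2\chi_{xz}\phi_{xz}\,dx\,dz.
\end{equation}

\emph{Step 2: The principal part.} We claim that
\begin{equation}\label{principal}
\mathcal F(\chi,\eta)=B_h(\chi,\cdot)-\br{Ph-F(h),\gamma\,\cdot\,}+O(\delta)\text{ in }\cW'.
\end{equation}
In this step $O(\delta)$ denotes a map that is bounded by $C\delta$ on the ball, together with its derivative. Every term is a convergent series of multilinear maps, so the same product estimates give both bounds.

By \eqref{Eest}, $Y_z-h$ and $\ep Y_x$ are $O(\delta)$ in $L^\infty_z\cH$, and $\nabla_\ep^2Y$ is $O(\delta)$ in $L^2_z\cH$. The change of variables thus turns $\partial_y^2$, $\ep\partial_x\partial_y$, and $\ep^2\partial_x^2$ into $h^{-2}\partial_z^2$, $h^{-1}\ep\partial_x\partial_z$, and $\ep^2\partial_x^2$, up to operators $k_2\nabla_\ep^2+k_1\nabla_\ep$. Here $k_2=O(\delta)$ in $L^\infty_z\cH$ and $k_1=O(\delta)$ in $L^2_z\cH$. Also, $\nabla_\ep\psi$ is bounded in $L^\infty_z\mathcal M$ and $\nabla_\ep^2\psi$ is bounded in $L^2_z\mathcal M$. By H\"older's inequality in $z$, the viscous terms in \eqref{weak} equal $B_h(\psi,\cdot)+O(\delta)$. The inertial term is $O(\Rey)$, because each of its summands contains the factor $\ep\partial_xu\in L^2_z\cH$ or $u_3\in L^\infty_z\cH$.

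Up to $O(\delta)$ in $L^2_z\cH$, the only entry of $\nabla_\ep^2(\psi-\chi)$ is $\partial_z^2(\psi-\chi)=(ch-A)\varpi''$. Its pairing with $h^{-1}\ep^2\phi_{xx}$ is $O(\delta)$, by one integration by parts in $x$ and \eqref{Zest}. Since $\int_0^1\varpi''\phi_{zz}\,dz=3\gamma\phi$, we obtain
\begin{equation}
B_h(\psi-\chi,\cdot)=\br{3h^{-3}(ch-A),\gamma\,\cdot\,}+O(\delta)=\br{1+F(h),\gamma\,\cdot\,}+O(\delta).
\end{equation}

It remains to treat $\sigma\kappa_\ep(h)'-\sigma h'''=\sigma\ep^{-1}\partial^2j(\ep h')$, where $j(t)=t(1+t^2)^{-1/2}-t=O(t^3)$. Set $|f|_*=\sigma\ep^{-1}\|\Lambda^{-3/2}f\|_{H^{12}_{\alpha_0}}$. The weight $\br\xi^{12}\br{\ep\xi}^{-3/2}$ increases with $|\xi|$, and it grows at most by the factor $n^{12}$ when $\xi$ is replaced by $n\xi$. Young's convolution inequality therefore gives
\begin{equation}
|f_1\cdots f_n|_*\le C^n\sum_i|f_i|_*\prod_{l\ne i}\|f_l\|_{\cH}.
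\end{equation}
We have $|\ep h'|_*\lesssim1$ and $\|\ep h'\|_{\cH}\lesssim\delta$. Summing the Taylor series of $j$ gives $|j(\ep h')|_*\lesssim\delta^2$, and likewise for the derivative. This proves \eqref{principal}.

\emph{Step 3: Inversion.} The principal part of \eqref{principal} vanishes at $(0,0)$ and is uniformly bounded in $C^2$. We add the condition $\int\eta H'=0$ and must solve the linearized problem
\begin{equation}
B_H(\chi,\cdot)-\br{(P-F'(H))\eta,\gamma\,\cdot\,}=f\in\cW',\qquad\int\eta H'=t\in\R.
\end{equation}
For $\chi\in W_0$, integrating the term $\chi_{zz}\chi_{xx}$ by parts gives
\begin{equation}
B_H(\chi,\chi)=\iint H^{-3}\chi_{zz}^2+2H^{-1}\ep^2\chi_{xz}^2+H\ep^4\chi_{xx}^2+O(\ep)\|\chi\|_W^2.
\end{equation}
So $B_H$ is uniformly coercive on $W_0$. Conjugation by the weight changes it by $O(\ep)$, and commutation with $\partial_x^j$ produces only terms with fewer $x$-derivatives. Testing on $W_0$ thus determines $\chi\in\cW_0$, with a uniform bound.

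What remains is $(P-F'(H))\eta=d$ for a given $d$ with $\Lambda^{-3/2}d\in\cH$. Substituting $\eta=-Kd+\eta_1$ turns this into $(P-F'(H))\eta_1=(1-F'(H))Kd$. Since $\|Kd\|_{\cH}\lesssim\|Kd\|_{\mathcal Z}=\|\Lambda^{-3/2}d\|_{\cH}$, Proposition \ref{front} gives a unique solution with the prescribed integral, again with a uniform bound. For small $\delta$, the contraction mapping principle now yields a zero of $\mathcal F$ with $\int\eta H'=0$ and $\|\chi\|_{\cW}+\|\eta\|_{\mathcal Z}\lesssim\delta$, at which the linearization is invertible.

\emph{Step 4: Regularity.} Call the resulting solution $(\bar u,\bar p,\bar h)$, and let $U(x)=\bar u(x,\bar h(x))$. Since $\varpi'(1)=3/2$, the bounds above give
\begin{equation}\label{borebounds}
\|\bar h-H\|_{C^9_b}+\bigl\|U-\tfrac12H^2(1+F(H))e_1\bigr\|_{C^9_b}\lesssim\delta.
\end{equation}
In the original variables, $\bar u$ solves the stationary Navier-Stokes equations in a uniformly $C^9$ layer with uniformly $C^9$ Dirichlet data. It is uniformly bounded in $L^\infty$, and in $H^1$ on cells of unit length. Local estimates for the Stokes system \cite{ADN} give
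\begin{equation}\label{lip}
|\bar u|+|\nabla_\ep\bar u|\lesssim1.
\end{equation}

If we replace $H$ by $H(\cdot+s)$ throughout, then the equations depend smoothly on $s$ and are solved by $(\chi,\eta)(\cdot+s)$. By the implicit function theorem this curve is smooth in $\cW_0\times\mathcal Z$. Hence all $x$-derivatives of $(\chi,\eta)$ lie in that space. In particular $\bar h,U\in C^\infty_b$, and the local estimates give $\bar u,\bar p\in C_b^\infty$. Finally, $\cosh(\alpha_0x)\partial_x\bar u\in L^2$. By interpolation, the solution and all of its derivatives converge like $e^{-\alpha|x|}$ for every $\alpha<\alpha_0$. The limits are the Nusselt flows because $F(1)=F(b)=0$.
\end{proof}

\section{The evolution near a bore}\label{sec_evol}

In this section we realize \eqref{nss} near the bore as a smooth dynamical system. We assume that $\Rey>0$ and that $\delta$ is small. Fix $\alpha\in(0,\alpha_0)$ with
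\begin{equation}\label{alpha}
\alpha+8\alpha^3<\min(1-c,\,c-b^2),
\end{equation}
and set $w=\cosh(\alpha x_1)$. Let $\ell=\ep L$, $\Gamma=\R\times(\R/\ell\mathbb Z)$, and $\Omega=\{x\in\Gamma,\ 0<y<\bar h(x_1)\}$. In the estimates we assume $L\ge1$; smaller periods are covered by passing to a multiple. The top boundary $\Sigma$ is identified with $\Gamma$ and has normal $N=(-\ep\bar h',0,1)$. We put $z=y/\bar h$, and we call $x$-derivatives at fixed $z$ tangential. The $L^2$ products on $\Omega$ and $\Gamma$ are $(\cdot,\cdot)$ and $\br{\cdot,\cdot}$, and both norms are written $\|\cdot\|$. We also write $\|v\|_j=\|wv\|_{H^j(\Omega)}$ and $|\eta|_r=\|w\eta\|_{H^r(\Gamma)}$.

A field $v$ on $\Omega$ is \emph{admissible} if $\dv_\ep v=0$ and $v|_{y=0}=0$. Its flux $Q[v]=\int_0^{\bar h}(v_1,v_2)\,dy$ satisfies
\begin{equation}\label{trace}
v\cdot N=-\ep\dv Q[v]\text{ on }\Sigma\quad\text{and}\quad\|wv\|+\|\Lambda^{1/2}(wv|_\Sigma)\|+\|\Lambda(wQ[v])\|\lesssim\|w\nabla_\ep v\|.
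\end{equation}
Conversely, given $Q$, put $\Xi=\varpi(z)EQ$. The field $\mathcal GQ=(\partial_y\Xi,-\ep\dv\Xi)$ is admissible, has flux $Q$, and obeys
\begin{equation}\label{lift}
\|\mathcal GQ\|\lesssim\|\Lambda^{1/2}Q\|\quad\text{and}\quad\|\nabla_\ep\mathcal GQ\|\lesssim\|\Lambda^{3/2}Q\|.
\end{equation}
For a weight $\omega(x_1)$ define $\Pi_\omega v=\omega v-\ep\omega'\bigl(\int_0^yv_1\bigr)e_3$. This map preserves admissibility, has inverse $\Pi_{1/\omega}$, and satisfies $Q[\Pi_\omega v]=\omega Q[v]$. Let $a(v,\phi)=\frac12(\mathbb D_\ep v,\mathbb D_\ep\phi)$. Korn's inequality holds uniformly, since $\Omega$ is a uniformly Lipschitz layer in the original variables. Each derivative falling on $w$ carries a factor $\ep$, so
\begin{equation}\label{korn}
\begin{gathered}
(v,\Pi_{w^2}v)=(1+O(\ep))\|wv\|^2,\qquad a(v,\Pi_{w^2}v)=(1+O(\ep))\,a(\Pi_wv,\Pi_wv),\\
\|w\nabla_\ep v\|^2\lesssim a(\Pi_wv,\Pi_wv)\lesssim\|w\nabla_\ep v\|^2.
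\end{gathered}
\end{equation}
For complex $v$ the $O(\ep)$ terms need not be real.

We now define the perturbation. Extend $\bar p$ and the stream function of $\bar u$ smoothly to $z\le2$ by a linear extension operator acting in $z$. Let $\Theta(x,y)=y+z(E\eta)(x,z)$, so that $(x,y)\mapsto(x,\Theta)$ maps $\Omega$ onto the layer of depth $h=\bar h+\eta$. Write
\begin{equation}\label{pert}
(u-\bar u)(x,\Theta)=\frac{1}{\Theta_y}\bigl(v_1,\ v_2,\ \ep\nabla\Theta\cdot(v_1,v_2)+\Theta_yv_3\bigr)\quad\text{and}\quad(p-\bar p)(x,\Theta)=q.
\end{equation}
This is a Piola transform, so $u$ is solenoidal and vanishes at $y=0$ exactly when $v$ is admissible. The flux of $u-\bar u$ is $Q[v]$.

Let $\cY^j$ consist of the functions whose tangential derivatives of order at most two have finite $\|\cdot\|_j$ norm. With all time norms taken on $(0,1)$ and $v$ admissible, define
\begin{align*}
\cX&=\{(v,\eta)\in\cY^1\times H^4_\alpha\},\\
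\mathbb E&=\{(v,q,\eta):v\in L^2\cY^2\cap H^1\cY^0,\ q\in L^2\cY^1,\ q|_\Sigma\in H^{1/4}H^2_\alpha,\ \eta\in L^2H^{9/2}_\alpha\cap H^1H^{7/2}_\alpha\},\\
\mathbb F&=L^2\cY^0\times\bigl(L^2H^{5/2}_\alpha\cap H^{1/4}H^2_\alpha\bigr)\times L^2H^{7/2}_\alpha.
\end{align*}
For elements of $\mathbb E$ we have $(v,\eta)\in C([0,1];\cX)$. A strong solution is one that lies in $\mathbb E$ on each unit time interval.

\begin{lem}\label{smoothmap}
Under \eqref{pert}, the residuals of the momentum, stress, and mass equations in \eqref{nss} define a smooth map from a neighborhood of $0\in\mathbb E$ to $\mathbb F$. Its derivative at $0$ sends $(v,q,\eta)$ to $(d_1,d_2,d_3)$, where
\begin{equation}\label{lin}
\begin{cases}
\Rey\ep\partial_tv+\Rey\bigl((\bar u-ce_1)\cdot\nabla_\ep v+v\cdot\nabla_\ep\bar u\bigr)-\dv_\ep\mathbb T(v,q)=d_1&\text{in }\Omega,\\
\mathbb T(v,q)N+\ep^{-1}(\cC\eta)N-\eta\beta-\ep\sum_{j=1}^2\partial_j(\eta Se_j)=d_2&\text{on }\Sigma,\\
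\partial_t\eta+\partial_1(V\eta)+\dv Q[v]=d_3&\text{on }\Gamma.
\end{cases}
\end{equation}
Here $V=U_1-c$ and $\cC\eta=g\eta-\sigma\dv(M\nabla\eta)$ with $M=\operatorname{diag}(|N|^{-3},|N|^{-1})$. The coefficients lie in $C_b^\infty$ and satisfy
\begin{equation}\label{coeff}
\|\beta-(1+F(H))e_1\|_{C^0_b}\lesssim\delta,\quad\|S\|_{C^1_b}\lesssim\ep,\quad\text{and}\quad\|M-I\|_{C^2_b}\lesssim\ep^2.
\end{equation}
\end{lem}
\begin{proof}
The algebra $\mathcal B=L^\infty_zH^2_\alpha$ multiplies $\cY^0=L^2_zH^2_\alpha$. The norm of $\mathbb E$ controls
\[
v,\ E\eta,\ \nabla_\ep E\eta,\ \nabla_\ep^2E\eta\text{ in }L^\infty\mathcal B
\quad\text{and}\quad
\nabla_\ep v,\ \nabla_\ep^2v,\ \partial_tv,\ \nabla_\ep q,\ \nabla_\ep^3E\eta,\ \partial_tE\eta,\ \partial_t\nabla_\ep E\eta\text{ in }L^2\cY^0.
\]
The momentum residual depends smoothly on the first list. It is affine in the second list, except for products $(\partial_tE\eta)\nabla_\ep v$, whose factors lie in $L^2\mathcal B$ and $L^\infty\cY^0$. The stress residual is affine in the traces of $\nabla_\ep v$, $q$, and $\nabla^2\eta$, which lie in the second factor of $\mathbb F$. Its coefficients are smooth functions of $\eta$, $\nabla\eta$, and $v|_\Sigma$. These lie in the algebra $L^\infty H^{5/2}_\alpha\cap H^{3/4}H^2_\alpha$, which multiplies that factor. The mass residual is
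\begin{equation}\label{mass}
\partial_t\eta+\partial_1\int_{\bar h}^{\bar h+\eta}(\bar u_1-c)\,dy+\dv Q[v],
\end{equation}
and it lies in $L^2H^{7/2}_\alpha$ by the identity in \eqref{trace}. This proves smoothness.

The first line of \eqref{lin} follows because the residual of $(\bar u,\bar p)$ vanishes on $\overline\Omega$ with all derivatives. The third follows from \eqref{mass}. For the second, put
\[
\bar{\mathbb T}=\mathbb T(\bar u,\bar p),\quad k=g\bar h-\sigma\kappa_\ep(\bar h),\quad S=\bar{\mathbb T}|_\Sigma+\ep^{-1}kI.
\]
The linearized stress residual is $\mathbb T(v,q)N+\ep^{-1}(\cC\eta)N+\eta(\partial_y\bar{\mathbb T})N-\ep\sum_j(\partial_j\eta)Se_j$. Since $\bar u-ce_1$ is tangent to $\Sigma$, the momentum equation gives
\[
(\partial_y\bar{\mathbb T})N=\dv_\ep\bar{\mathbb T}-\ep(\bar{\mathbb T}|_\Sigma e_1)'=\Rey\ep VU'-e_1+k'e_1-\ep S'e_1.
\]
This yields the second line with $\beta=(1-k')e_1-\Rey\ep VU'$. The bounds on $\beta$ and $M$ follow from \eqref{borebounds} and \eqref{ode}. Finally, let $\tau=(1,0,\ep\bar h')/|N|$. Since $SN=0$ and $\dv_\ep\bar u=0$, the matrix of $S$ in the basis $(\tau,e_2,N/|N|)$ is $2\ep|N|^{-1}(\tau\cdot U')\operatorname{diag}(2,1,0)$. This gives the bound on $S$.
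\end{proof}

By the \emph{resolvent problem} we mean \eqref{lin} with $\partial_t$ replaced by $\lambda\in\mathbb C$, for admissible $v$. In the remainder of this section constants may depend on all of the parameters.

\begin{prop}\label{maxreg}
There exists $\lambda_1\ge1$ such that for $\Re\lambda\ge\lambda_1$ the resolvent problem has a unique solution for which the left side below is finite, and
\begin{equation}\label{mr}
|\lambda|\|v\|_0+\|v\|_2+\|q\|_1+|\lambda|^{1/4}|q|_0+|\lambda||\eta|_{3/2}+|\eta|_{5/2}\lesssim\|d_1\|_0+|d_2|_{1/2}+|\lambda|^{1/4}|d_2|_0+|d_3|_{3/2}.
\end{equation}
The same holds with two tangential derivatives added to every norm.
\end{prop}
\begin{proof}
We use the following observation twice. Transfer admissible fields to $\Gamma\times(0,1)$ by the Piola transform and remove the weight by $\Pi_w$. The spaces then become invariant under the translations $\tau_s$ in $x$, and our operators have $C_b^\infty$ coefficients. If such an operator $\mathcal L$ is invertible, then $\tau_s\mathcal L^{-1}\tau_{-s}=(\tau_s\mathcal L\tau_{-s})^{-1}$ is smooth in $s$. Hence the iterated commutators of $\mathcal L^{-1}$ with tangential derivatives obey the same bounds as $\mathcal L^{-1}$.

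\emph{Step 1: The Stokes problem.} For $\Re\lambda\ge0$ consider $\Rey\ep\lambda v-\dv_\ep\mathbb T(v,q)=d_1$ with $\mathbb T(v,q)N=d_2$. We test with $\Pi_{w^2}\phi$. By \eqref{korn}, the modulus of the resulting form at $\phi=v$ is at least a multiple of $|\lambda|\|v\|_0^2+\|v\|_1^2$. The Lax-Milgram lemma gives a unique weak solution. Using $|v|_0^2\lesssim\|v\|_0\|v\|_1$, we get
\begin{equation}\label{st1}
|\lambda|^{1/2}\|v\|_0+\|v\|_1\lesssim\br\lambda^{-1/2}\|d_1\|_0+\min\bigl(\br\lambda^{-1/4}|d_2|_0,\,|d_2|_{-1/2}\bigr).
\end{equation}
We apply the local $H^2$ estimates for the stationary Stokes system \cite{ADN,Beale} on unit cells, where the stress condition fixes the constant in the pressure. Summing them with the weight gives
\begin{equation}\label{st2}
\|v\|_2+\|q\|_1\lesssim\|d_1\|_0+|\lambda|\|v\|_0+|d_2|_{1/2}.
\end{equation}
For $d_1=0$ and $d_2=-jN$, put $D_\lambda j=-v\cdot N|_\Sigma$. These two estimates show that
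\begin{equation}\label{Dest}
|D_0j|_{1/2}\lesssim|j|_{-1/2},\quad|D_0j|_{3/2}\lesssim|j|_{1/2},\quad\text{and}\quad|(D_\lambda-D_0)j|_{3/2}\lesssim|\lambda|^{1/2}|j|_{-1/2}.
\end{equation}

\emph{Step 2: The surface equation without inertia.} The field defining $D_0j$ satisfies $a(v,\phi)=\ep\br{j,\dv Q[\phi]}$. Testing with $\phi=\Pi_w\mathcal GQ$ gives $|\nabla j|_{-3/2}\lesssim\|v\|_1$, and so $|j|_{-1/2}\lesssim\|v\|_1+|j|_{-1}$. Testing with $\phi=\Pi_{w^2}v$ gives $\|v\|_1^2\lesssim\Re\br{wD_0j,wj}+C|j|_{-1}\|v\|_1$. Thus $\tilde D=wD_0w^{-1}$ satisfies
\begin{equation}\label{garding}
\Re\br{\tilde Df,f}\ge c_0\|f\|_{H^{-1/2}}^2-C\|f\|_{H^{-1}}^2\text{ for some }c_0>0.
\end{equation}
By the opening observation, $[\partial_i,\tilde D]$ maps $H^{-1/2}$ to $H^{1/2}$.

Let $B=V\partial_1+\ep^{-2}D_0\cC$. Up to an operator bounded on $H^{3/2}$, we have $wBw^{-1}=V\partial_1+\ep^{-2}\tilde D\cC$. Give $H^2(\Gamma)$ the inner product $(f,\zeta)_*=\br{f,\zeta}+\sum_i\br{\partial_if,\cC\partial_i\zeta}$. Since $\sigma>0$, the operator $1-\sum_i\partial_i\cC\partial_i$ is positive and elliptic of order four. So this product identifies $H^{3/2}$ with the dual of $H^{5/2}$. We commute $\partial_i$ with $\tilde D\cC$, integrate the transport term by parts, and apply \eqref{garding} to $\cC\partial_if$. The result is
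\begin{equation}
\Re(wBw^{-1}f,f)_*\ge c_1\|f\|_{H^{5/2}}^2-C\|f\|_{H^2}^2\text{ for some }c_1>0.
\end{equation}
For large $\Re\lambda$, the Lax-Milgram lemma shows that $\lambda+B:H^{5/2}_\alpha\to H^{3/2}_\alpha$ is invertible, with $|\lambda||\eta|_{3/2}+|\eta|_{5/2}\lesssim|(\lambda+B)\eta|_{3/2}$.

\emph{Step 3: Conclusion.} First omit from \eqref{lin} the convective terms and the terms containing $\beta$, $S$, and $V'$. Let $v^\circ$ be the solution from Step 1 with data $(d_1,d_2)$. The problem is then equivalent to
\begin{equation}
(\lambda+B)\eta+\ep^{-2}(D_\lambda-D_0)\cC\eta=d_3+\ep^{-1}v^\circ\cdot N.
\end{equation}
By \eqref{Dest}, the second term has norm $O(|\lambda|^{1/2}|\eta|_{3/2})$ in $H^{3/2}_\alpha$. For large $\Re\lambda$ the equation is therefore solved by a Neumann series. The bounds for $v$ and $q$ follow from \eqref{st1} and \eqref{st2}. The bound for $|\lambda|^{1/4}|q|_0$ follows from the normal component of the stress condition and interpolation. In the norm on the right of \eqref{mr}, the omitted terms are at most $C|\lambda|^{-1/2}$ times the left side, so a second Neumann series restores them. The opening observation supplies the tangential derivatives.
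\end{proof}

\begin{prop}\label{flow}
The homogeneous system \eqref{lin} defines a strongly continuous semigroup $e^{t\mathcal A}$ on $\cX$. For small data in $\cX$, the system \eqref{nss} has a unique small solution in $\mathbb E$, which depends smoothly on the data. The time-one map $\mathcal T$ conserves $\int\eta\,dx$ and satisfies $D\mathcal T(0)=e^{\mathcal A}$.
\end{prop}
\begin{proof}
We show that \eqref{lin} and the initial trace together define an isomorphism $\mathbb E\to\mathbb F\times\cX$. The trace has a bounded right inverse. Indeed, after flattening and removing the weight, we may apply the Stokes semigroup of the flat slab to $v_0$ and $\exp(-t(1-\Delta)^{1/2})$ to $\eta_0$. It thus suffices to consider zero initial data.

Extension by zero is bounded on $H^{1/4}(0,1)$. Proposition \ref{maxreg} and the Paley-Wiener theorem therefore give a solution, through a causal solution operator. A homogeneous solution with zero initial data can be extended beyond $t=1$ with compact support. It then solves a problem whose data vanish for $t<1$, so it is zero by causality. This proves the isomorphism property, which gives the semigroup. The rest follows from Lemma \ref{smoothmap}, the inverse function theorem, and \eqref{mass}.
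\end{proof}

The $\mathbb E$ norm of a homogeneous solution on $(n,n+1)$ is controlled by its $\cX$ norm at time $n$. Suppose that $(v_0,\eta_0)$ lies in a closed invariant subspace on which the growth bound of $e^{t\mathcal A}$ is less than $\Re\lambda$. Taking Laplace transforms, we see that $(\lambda-\mathcal A)^{-1}(v_0,\eta_0)$ lies in $\cY^2\times H^{9/2}_\alpha$ and solves the resolvent problem with data $(\Rey\ep v_0,0,\eta_0)$.

\section{Uniform resolvent estimates}\label{sec_res}

We now compare the resolvent problem with the linearization of \eqref{lub} about $H=H_\sigma$, which is
\begin{equation}\label{L}
\mathcal L_\sigma\eta=\partial_1\bigl(mF'(H)\eta\bigr)+\dv\bigl(m\nabla(g-\sigma\Delta)\eta\bigr),\quad\text{where }m=H^3/3.
\end{equation}
Note that $mF'(H)=c-H^2(1+F(H))$. Constants once again depend only on $b$. The small parameter is
\begin{equation}\label{mu}
\mu=\bigl(\Ca^{1/3}+\Rey\,\Ca^{-1/3}\bigr)^{1/2}.
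\end{equation}
For $\mu\le1$ we have $\ep\le\delta\le\mu^2$, $\Rey\sigma/\ep\le\mu^2$, and $\ep^3\le\sigma$.

Consider a solution of the resolvent problem with $d_2=0$ for which the left side of \eqref{mr} is finite. Put $\tilde\eta=w\eta$ and
\begin{equation}
\begin{gathered}
\nv=\|w\nabla_\ep v\|,\quad\nh=\|\tilde\eta\|+\sigma^{1/2}\|\nabla\tilde\eta\|,\quad\np=\sigma\|\Lambda^{-1/2}\Delta\tilde\eta\|,\\
\nd=\|wd_1\|+|d_3|_1,\quad\nn=\nv+\nh+\np+\nd.
\end{gathered}
\end{equation}

\begin{prop}\label{uniform}
If $\mu$ is sufficiently small, then for every $\lambda$ with $\Re\lambda\ge0$ we have
\begin{equation}\label{u1}
\nn\lesssim|\eta|_{-4}+\nd
\end{equation}
and
\begin{equation}\label{u2}
|(\lambda-\mathcal L_\sigma)\eta-d_3|_{-4}\lesssim\mu(1+|\lambda|)\nn+\|wd_1\|.
\end{equation}
\end{prop}
\begin{proof}
Since $\ep^3\le\sigma$, we have $\ep^2\|\tilde\eta\|_{H^1}\lesssim\ep^{1/2}\nh\le\mu\nh$. We test \eqref{lin} with an admissible field $\phi$ and use \eqref{lip}, \eqref{trace}, and \eqref{coeff}. This gives
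\begin{equation}\label{wf}
\Rey\ep\lambda(v,\phi)+a(v,\phi)-\br{\cC\eta,\dv Q[\phi]}=\br{(1+F(H))\eta,\phi_1}+O\bigl(\mu\nn+\|wd_1\|\bigr)\|w^{-1}\nabla_\ep\phi\|.
\end{equation}
Writing $Q=Q[v]$, the last line of \eqref{lin} is
\begin{equation}\label{kin}
\lambda\eta=d_3-\partial_1(V\eta)-\dv Q.
\end{equation}
By \eqref{coeff} we also have
\begin{equation}\label{Cw}
w\cC\eta=(g-\sigma\Delta)\tilde\eta+f_1+f_2,\quad\text{with }\|f_1\|\lesssim\sigma^{1/2}\nh\text{ and }\|\Lambda^{-1/2}f_2\|\lesssim\ep^2\np.
\end{equation}
In particular, $\|\Lambda^{-1/2}(w\cC\eta)\|\lesssim\np+\nh$. The rest of the proof consists of choices of $\phi$.

\emph{Step 1: The surface.} Take $\phi=\Pi_w\mathcal G\nabla\zeta$, whose flux is $w\nabla\zeta$. Then \eqref{lift}, \eqref{wf}, and \eqref{Cw} give
\begin{equation}\label{press}
|\br{(g-\sigma\Delta)\tilde\eta,\Delta\zeta}|\lesssim\nn\|\Lambda^{3/2}\nabla\zeta\|+\nn\,\Rey\ep\|\Lambda^{1/2}\nabla(\lambda\zeta)\|+\sigma^{1/2}\nh\|\Delta\zeta\|.
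\end{equation}
We choose $\zeta$ to be a Fourier multiplier applied to $\tilde\eta$, so that \eqref{kin} eliminates $\lambda$.

First let $\zeta=\sigma\Lambda^{-1}\tilde\eta$. The left side of \eqref{press} is at least $\np^2$. We have $\|\Delta\zeta\|\le\np$ and $\|\Lambda^{3/2}\nabla\zeta\|\lesssim\nh+\ep\np$. By \eqref{trace},
\[
\|\Lambda^{-1/2}\nabla(w\dv Q)\|\le\ep^{-2}\|\Lambda^{1/2}(wv\cdot N)\|\lesssim\ep^{-2}\nv.
\]
Hence \eqref{kin} gives $\Rey\ep\|\Lambda^{1/2}\nabla(\lambda\zeta)\|\lesssim\Rey\ep(\nd+\np+\nh)+(\Rey\sigma/\ep)\nv\lesssim\mu\nn$. We conclude that
\begin{equation}\label{e1}
\np^2\lesssim\nh\nn+\mu\nn^2.
\end{equation}

Next let $\zeta=(J^2-\Delta)^{-1}\tilde\eta$ with $J\ge1$. Then $\sigma^{1/2}\|\Delta\zeta\|\le\nh/J$ and
\[
\|\Lambda^{3/2}\nabla\zeta\|\le J^{-1}\|\tilde\eta\|+\ep^2\|\nabla\tilde\eta\|\lesssim(J^{-1}+\mu)\nh.
\]
From \eqref{kin} we get
\[
\ep\|\Lambda^{1/2}\nabla(\lambda\zeta)\|\lesssim\ep\|\Lambda(\lambda\tilde\eta)\|_{H^{-1}}\lesssim\ep\bigl(\nd+\|\Lambda\tilde\eta\|+\|\Lambda(wQ)\|\bigr)\lesssim\mu\nn.
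\]
The symbol on the left of \eqref{press} is $(g+\sigma|\xi|^2)|\xi|^2/(J^2+|\xi|^2)$. It is nonnegative, and since $g+\sigma=1$ it is at least $(1+\sigma|\xi|^2)/4$ for $|\xi|\ge J$. Therefore
\begin{equation}\label{e2}
\nh^2\lesssim(J^{-1}+\mu)\nn^2+J^{10}|\eta|_{-4}^2.
\end{equation}

\emph{Step 2: The velocity.} Take $\phi=\Pi_{w^2}v$ and put $I=\br{\cC\eta,\dv(w^2Q)}$. By \eqref{korn},
\begin{equation}\label{en}
\Rey\ep\lambda(1+O(\ep))\|wv\|^2+(1+O(\ep))\,a(\Pi_wv,\Pi_wv)=I+O\bigl((\nh+\nd+\mu\nn)\nv\bigr).
\end{equation}
From \eqref{trace} and \eqref{Cw} we have $|I|\lesssim\ep^{-1}(\np+\nh)\nv$. Multiplying \eqref{en} by $\ep$ and taking moduli gives
\begin{equation}\label{imag}
\Rey\ep^2|\lambda|\|wv\|^2\lesssim(\np+\nh)\nv+\ep\nn^2.
\end{equation}
This controls the nonreal error in the first term of \eqref{en}, however large $|\lambda|$ is.

The operator $\cC_w\eta=gw^2\eta-\sigma\dv(w^2M\nabla\eta)$ is symmetric and nonnegative, and $w^2\cC\eta-\cC_w\eta=\sigma(w^2)'M_{11}\partial_1\eta$. Integrating the contribution of this difference by parts, we find that
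\[
I=\br{\cC_w\eta,\dv Q}+O\bigl((\np+\nh)\nv\bigr).
\]
By \eqref{kin},
\[
\Re\br{\cC_w\eta,\dv Q}=-(\Re\lambda)\br{\cC_w\eta,\eta}-\Re\br{\cC_w\eta,\partial_1(V\eta)}+\Re\br{\cC_w\eta,d_3}\le C\nh(\nh+\nd),
\]
where we used $\Re\lambda\ge0$ and integrated the transport term by parts. The real part of \eqref{en}, together with \eqref{imag}, now gives
\begin{equation}\label{e3}
\nv^2\lesssim(\np+\nh+\nd)\nn+\mu\nn^2.
\end{equation}
For small $\mu$, \eqref{e3} implies $\nn\lesssim\np+\nh+\nd$. Then \eqref{e1} implies $\nn\lesssim\nh+\nd$. Fixing $J$ large in \eqref{e2} proves \eqref{u1}.

\emph{Step 3: The lubrication equation.} Let $\zeta\in C_c^\infty(\Gamma)$ with $\|\zeta/w\|_{H^4}\le1$. Let $\phi$ be the admissible field with $(\phi_1,\phi_2)=(\bar hy-y^2/2)\nabla\zeta$. Then $Q[\phi]=(\bar h^3/3)\nabla\zeta$ and $\phi_1|_\Sigma=(\bar h^2/2)\partial_1\zeta$. Up to errors of size $O(\ep)$ in $wL^2$, the only entries of $\mathbb D_\ep\phi$ are those in positions $(i,3)$ and $(3,i)$, $i=1,2$, and they equal $(\bar h-y)\partial_i\zeta$. Thus
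\[
a(v,\phi)=\sum_{i=1}^2\bigl(\partial_yv_i+\ep\partial_iv_3,\,(\bar h-y)\partial_i\zeta\bigr)+O(\ep\nv)=\br{Q,\nabla\zeta}+O(\ep\nv).
\]
No boundary terms arise here, since $v=0$ on the bottom and $\bar h-y=0$ on $\Sigma$. By \eqref{wf}, \eqref{borebounds}, and \eqref{coeff},
\[
\br{Q,\nabla\zeta}=\br{\eta,(g-\sigma\Delta)\dv(m\nabla\zeta)}+\br{\tfrac12H^2(1+F(H))\eta,\partial_1\zeta}+O\bigl(\mu(1+|\lambda|)\nn+\|wd_1\|\bigr).
\]
On the other hand, \eqref{kin} says that $\br{\lambda\eta-d_3,\zeta}=\br{V\eta,\partial_1\zeta}+\br{Q,\nabla\zeta}$. Since $V+\frac12H^2(1+F(H))=-mF'(H)+O(\delta)$ by \eqref{borebounds}, these two identities prove \eqref{u2}.
\end{proof}

\section{Stability and fingering}\label{sec_stab}

In this final section we transfer spectral information from $\mathcal L_\sigma$ to the nonlinear Navier-Stokes flow, and we then obtain that information at $\sigma=0$ and $\sigma=1$. We write $\mathcal L_{\sigma,\ell}$ for the operator \eqref{L} on $H^{-4}_\alpha(\Gamma)$ when the period is $\ell$.

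\begin{lem}\label{fred}
Let $\sigma\in[0,1]$ and $\ell>0$. The spectrum of $\mathcal L=\mathcal L_{\sigma,\ell}$ in $\{\Re\lambda\ge0\}$ consists of finitely many isolated eigenvalues, whose eigenfunctions lie in every $H^k_\alpha$. Let $\mathcal K\subseteq\{\Re\lambda\ge0\}$ be closed, and suppose that no $\lambda\in\mathcal K$ has an eigenfunction of mean zero. Then there exists $C=C(b,\sigma,\ell,\mathcal K)$ such that
\begin{equation}\label{lres}
(1+|\lambda|)|\eta|_{-4}\le C|(\lambda-\mathcal L)\eta|_{-4}\text{ for all }\lambda\in\mathcal K\text{ and }\eta\in H^0_\alpha\text{ with }\int\eta\,dx=0.
\end{equation}
\end{lem}
\begin{proof}
The operator $-w\mathcal Lw^{-1}$ is strongly elliptic, of order four if $\sigma>0$ and of order two if $\sigma=0$, and it has $C_b^\infty$ coefficients. It is therefore sectorial on each Sobolev space, which gives invertibility and \eqref{lres} for large $|\lambda|$. As $x_1\to\pm\infty$, the operator $w\mathcal Lw^{-1}$ tends to one with symbol
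\[
(c-H^2)(i\xi_1\mp\alpha)+m(gX-\sigma X^2),\quad\text{where }X=\alpha^2-|\xi|^2\mp2i\alpha\xi_1\text{ and }H=H(\pm\infty).
\]
We have $\Re X\le\alpha^2$ and $\Re X^2\ge|\xi|^4-6\alpha^2|\xi|^2+\alpha^4\ge-8\alpha^4$. By \eqref{alpha}, the real part of the symbol is bounded above by a negative constant. Hence $\lambda-\mathcal L$ is Fredholm in a neighborhood of the closed right half plane, and the analytic Fredholm theorem gives the first assertion. A Fredholm operator that is injective on a closed subspace is bounded below on it. Compactness then gives \eqref{lres} on bounded subsets of $\mathcal K$.
\end{proof}

We will use two standard theorems. The Gearhart-Pr\"uss theorem \cite{Pruss} states that if the resolvent of the generator of a strongly continuous semigroup on a Hilbert space is uniformly bounded on $\{\Re\lambda>\omega\}$, then the growth bound is less than $\omega$. Theorem 5.1.5 of Henry \cite{Henry} implies that a fixed point of a $C^2$ map on a Banach space is unstable if the derivative there has spectral radius greater than one.

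\begin{thm}\label{transfer}
Let $\sigma_*\in[0,1]$, $\ell_*>0$, and $\mathcal L_*=\mathcal L_{\sigma_*,\ell_*}$. There exists $\mu_*>0$ such that the following hold whenever $\Rey>0$ and $\mu+|\sigma-\sigma_*|+|\ep L-\ell_*|<\mu_*$.
\begin{enumerate}
\item If $\mathcal L_*$ has no eigenfunction of mean zero with $\Re\lambda\ge0$, then the bore is asymptotically stable with period $L$.
\item If $\mathcal L_*$ has an eigenvalue with positive real part, then the bore is unstable with period $L$. Moreover, $e^{t\mathcal A}$ has positive growth bound on the corresponding Fourier mode in $x_2$.
\end{enumerate}
\end{thm}
\begin{proof}
\emph{Step 1: A uniform bound.} We identify functions of period $\ell=\ep L$ and $\ell_*$ by rescaling $x_2$. We write $o(1)$ for quantities that tend to zero with $\mu_*$. By Proposition \ref{front}, $|(\mathcal L_{\sigma,\ell}-\mathcal L_*)\eta|_{-4}\le o(1)|\eta|_0$. So \eqref{u2} gives
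\begin{equation}\label{u3}
|(\lambda-\mathcal L_*)\eta-d_3|_{-4}\le o(1)(1+|\lambda|)\nn+C\|wd_1\|.
\end{equation}
Let $\mathcal K$ satisfy the hypothesis of Lemma \ref{fred} for $\mathcal L_*$. If $\lambda\in\mathcal K$ and $\int\eta=0$, then \eqref{lres} and \eqref{u3} give $|\eta|_{-4}\le o(1)\nn+C\nd$. For small $\mu_*$, \eqref{u1} then yields
\begin{equation}\label{u4}
\nn\le C\nd.
\end{equation}

\emph{Step 2: Linear stability.} In the first case we take $\mathcal K=\{\Re\lambda\ge0\}$ and fix the parameters. Let $\cX_0\subset\cX$ be the invariant subspace on which $\int\eta=0$, and let $\omega$ be the growth bound of $e^{t\mathcal A}$ on it. Suppose that $\omega\ge0$. For $\Re\lambda>\omega$ and $(v_0,\eta_0)\in\cX_0$, put $(v,\eta)=(\lambda-\mathcal A)^{-1}(v_0,\eta_0)$. Then \eqref{u4} bounds $\|v\|_0+|\eta|_0$ by $C\|(v_0,\eta_0)\|_{\cX}$. The same pair solves the resolvent problem at $\lambda+\lambda_1$ with data $(\Rey\ep(v_0+\lambda_1v),0,\eta_0+\lambda_1\eta)$. Proposition \ref{maxreg} gives
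\[
\|v\|_{\cY^2}+|\eta|_{9/2}\le C\bigl(\|(v_0,\eta_0)\|_{\cX}+\|v\|_{\cY^0}+|\eta|_{7/2}\bigr).
\]
We interpolate the last two terms between the left side and $\|v\|_0+|\eta|_0$. It follows that the resolvent is uniformly bounded on $\{\Re\lambda>\omega\}$, which contradicts the Gearhart-Pr\"uss theorem. Hence $\omega<0$.

\emph{Step 3: Nonlinear stability.} Choose an equivalent norm on $\cX_0$ in which $\|e^{\mathcal A}\|<1$. Since $\alpha<\alpha_0$, the bore translated by a small distance $s$ is a steady solution of size $O(|s|)$ in $\mathbb E$. It gives a fixed point $(v^s,\eta^s)$ of $\mathcal T$ with $\int\eta^s=(1-b)\ell s$. Given small data, choose $s$ so that the masses agree. Near $0$, the derivative $D\mathcal T$ preserves $\cX_0$ and is a uniform strict contraction on it. So $\mathcal T$ contracts a ball of fixed radius about $(v^s,\eta^s)$ in the affine space $(v^s,\eta^s)+\cX_0$. This gives global existence and exponential convergence at integer times. The smooth dependence in Proposition \ref{flow} covers the intermediate times.

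\emph{Step 4: Instability.} In the second case let $\mathcal L_*\eta_0=\lambda_0\eta_0$ with $\Re\lambda_0>0$, where $\eta_0\ne0$ is a single Fourier mode in $x_2$. Integration shows that $\int\eta_0=0$. Let $\mathcal K\subset\{\Re\lambda>0\}$ be a small circle about $\lambda_0$ that avoids the spectrum of $\mathcal L_*$. Suppose that the growth bound of $e^{t\mathcal A}$ on this Fourier mode of $\cX_0$ is at most $0$. Then $(v,\eta)(\lambda)=(\lambda-\mathcal A)^{-1}(0,\eta_0)$ is holomorphic for $\Re\lambda>0$. On $\mathcal K$, \eqref{u4} and \eqref{u3} give $|(\lambda-\mathcal L_*)\eta-\eta_0|_{-4}=o(1)$. By \eqref{lres},
\[
\sup_{\lambda\in\mathcal K}\bigl|\eta(\lambda)-(\lambda-\lambda_0)^{-1}\eta_0\bigr|_{-4}=o(1).
\]
Integrating around $\mathcal K$ gives $|\eta_0|_{-4}=o(1)$, which is false for small $\mu_*$. So the growth bound is positive, and $e^{\mathcal A}$ has spectral radius greater than one on $\cX_0$. Henry's theorem, applied to the restriction of $\mathcal T$ to $\cX_0$, completes the proof.
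\end{proof}

It remains to verify the spectral hypotheses at the two endpoints.

\begin{proof}[Proof of Theorem \ref{main_stable}]
Let $H=H_0$ and $\varrho=-H'=F(H)>0$. Since $\varrho'=-F'(H)\varrho$, an eigenfunction $\eta(x_1)e^{ikx_2}$ of $\mathcal L_{0,\ell}$ solves
\begin{equation}\label{fp}
\bigl(m\varrho(\eta/\varrho)'\bigr)'=(\lambda+mk^2)\eta.
\end{equation}
Suppose that $\Re\lambda\ge0$. At $+\infty$ the coefficients converge exponentially, and the characteristic roots are
\[
\tfrac12\Bigl(-F'(b)\pm\sqrt{F'(b)^2+4(k^2+3\lambda/b^3)}\Bigr).
\]
The square root has real part at least $F'(b)$. Thus one root has nonnegative real part and the other has real part at most $-F'(b)$. Since $\eta$ decays exponentially and $\varrho$ is comparable to $e^{-F'(b)x_1}$, we obtain $|\eta|+|\eta'|\le C\varrho$. The same argument applies at $-\infty$. We may therefore multiply \eqref{fp} by $\bar\eta/\varrho$ and integrate, to get
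\[
\int_\R(\lambda+mk^2)\frac{|\eta|^2}{\varrho}+m\varrho\,|(\eta/\varrho)'|^2\,dx_1=0.
\]
Hence $\lambda=k=0$ and $\eta$ is a multiple of $\varrho$, whose mean is not zero.

The first item of Theorem \ref{transfer} thus applies at $\sigma_*=0$ for every $\ell_*$. By compactness, one smallness condition on $\mu+\sigma$ serves all $\ep L\in[\ell_0,2\ell_0]$. Our hypotheses give $\mu^2\le\delta_1^{1/3}+\delta_1$ and $\sigma\le\sigma/g^3\le\delta_1$. They also give $\ep L\le\ell_0$, so some integer multiple of $\ep L$ lies in $[\ell_0,2\ell_0]$. By uniqueness, a solution keeps the period of its data, and stability with period $L$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_unstable}]
Let $H=H_1$. On functions $\eta(x_1)e^{ikx_2}$, the operator $\mathcal L_1$ acts as
\begin{equation}
\mathcal L^k\eta=\bigl(m(F'(H)\eta-\eta''')\bigr)'+k^2\bigl(m\eta''+(m\eta')'\bigr)-k^4m\eta.
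\end{equation}
By Lemma \ref{fred} and its proof, $0$ is an isolated eigenvalue of $\mathcal L^0$ of finite multiplicity. By Proposition \ref{front}, the kernel is spanned by $H'$. The range consists of functions of mean zero, while $\int H'=b-1$. So the eigenvalue is algebraically simple. Analytic perturbation theory \cite{Kato} provides, for small $k$, a real eigenvalue $\lambda(k)$ with eigenfunction $H'+O(k^2)$. Integrating the eigenvalue equation over $\R$ gives
\begin{equation}\label{longwave}
\lambda(k)=-\frac{k^2}{1-b}\int_\R mH'''\,dx_1+O(k^4)=-\frac{k^2}{1-b}\int_\R H(H')^3\,dx_1+O(k^4).
\end{equation}
By Lemma \ref{sign}, there exists $k_0>0$ such that $\lambda(k)>0$ for $0<k\le k_0$.

Set $\ell'=2\pi/k_0$ and $\ell_1=2\ell'$. The second item of Theorem \ref{transfer} applies at $\sigma_*=1$ for every $\ell_*\in[\ell',2\ell']$, with $k=2\pi/\ell_*$. By compactness, one smallness condition on $\mu+g$ serves all of these periods. Our hypotheses give $\mu^2\le\delta_2^{1/3}+\delta_2$ and $g^3\le g^3/\sigma\le\delta_2$. For small $\delta_2$ we also have $\ep=(\sigma\Ca)^{1/3}\ge\Ca^{1/3}/2$, so $\ep L\ge\ell'$. Choose an integer $n$ with $\ep L/n\in[\ell',2\ell']$. The bore is unstable with period $L/n$, and hence with period $L$.
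\end{proof}

\end{document}
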